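\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

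\title[The Tits alternative and the closing lemma]{The Tits alternative and the closing lemma for non-cocompact actions on CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a group of isometries of a proper, geodesically complete CAT(0) space $X$ that satisfies the duality condition of Chen and Eberlein. We prove the Tits alternative for $\Gamma$: it contains a nonabelian free subgroup unless $X$ is Euclidean. No cocompactness, discreteness, visibility or packing hypothesis is needed. We then show that duality does not follow from fullness of the limit set. There is a discrete group acting with full limit set on a geodesically complete CAT(0) $2$-complex that has rank one geodesics, none of which is periodic. This disproves the closing lemma conjecture of Ballmann and Buyalo in the generality in which it was posed.
\end{abstract}

\maketitle

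\section{Introduction}

Tits \cite{Ti} proved that a linear group in characteristic zero is either virtually solvable or contains a nonabelian free subgroup. This dichotomy, the \emph{Tits alternative}, is expected for many groups acting on nonpositively curved spaces. Versions of it are known for finite-dimensional cube complexes \cite{CS}, for triangle complexes \cite{OP}, and for geometric actions on geodesically complete spaces without $3$-flats \cite{St3}. Hou, Izeki, Ji, Karlsson and Wu \cite{HIJKW} showed that torsion subgroups of CAT(0) groups are finite. Without cocompactness or a cell structure, Ji and Wu \cite{JW} obtained the alternative for finitely generated discrete groups acting on visibility spaces with bounded packing.

These results are all partial answers to the following problem; compare \cite[Question 1.1]{JW}.

\begin{question}\label{q:tits}
Which groups of isometries of proper CAT(0) spaces satisfy the Tits alternative? In particular, what can be said without visibility?
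\end{question}

Some hypothesis is needed, because Thompson's group $F$ acts properly on a proper CAT(0) space \cite{Fa}. The classical hypothesis is due to Chen and Eberlein \cite{CE}. A group $\Gamma$ of isometries of $X$ satisfies the \emph{duality condition} if for every geodesic line $\tau$ there are $\gamma_j\in\Gamma$ with
\[
\gamma_j o\to\tau(\infty)\qquad\text{and}\qquad \gamma_j^{-1}o\to\tau(-\infty),
\]
where $o\in X$ is any point. It holds, for instance, for the fundamental group of a complete nonpositively curved manifold of finite volume. For Hadamard manifolds, the Tits alternative under this condition is a consequence of rank rigidity \cite{BE,EH,Ba}, whose proof uses the smooth structure in an essential way. Our first result extends it to singular spaces.

\begin{theorem}\label{thm:tits}
Let $X$ be a proper, geodesically complete CAT(0) space, and let $\Gamma$ be a group of isometries of $X$ satisfying the duality condition. Then exactly one of the following holds:
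\begin{enumerate}
\item $\Gamma$ contains a nonabelian free subgroup;
\item $\Gamma$ is virtually solvable and $X$ is a Euclidean space.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[(a)] The group need not be finitely generated, discrete or cocompact. The space may contain flats of any dimension and need not have bounded packing. In a visibility space every line has rank one, and free subgroups come from north--south dynamics. The content of Theorem \ref{thm:tits} is the opposite case, in which every line lies in a flat plane.
\item[(b)] The theorem does not settle Question \ref{q:tits}. Duality forces the limit set $\cL(\Gamma)$ to be the whole boundary $X(\infty)$. So the result says nothing about arbitrary subgroups of CAT(0) groups, and it does not contain the theorem of \cite{JW}.
\end{enumerate}
\end{remark}

Recall that a line has \emph{rank one} if it does not bound a flat half-plane, and that an isometry has rank one if it translates such a line. The proof of Theorem \ref{thm:tits} also gives a dynamical criterion for such isometries to exist.

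\begin{theorem}\label{thm:minimal}
Let $X$ be a proper, geodesically complete CAT(0) space that is not Euclidean. Every group of isometries that has unbounded orbits and acts minimally on $X(\infty)$ contains a rank one isometry.
\end{theorem}

The minimal case was left aside in the work of Ricks \cite{Ri}. In the work of Stadler \cite{St1,St2}, the starting point in higher rank is a periodic flat. Here no periodic flat is available.

Let us describe the argument. By a theorem of Ontaneda and Ricks \cite{OR}, the parallel set of a generic line is a flat $F$ of some dimension $k$. The Busemann functions of $F(\infty)$ attach a convex body $K(x)\subset\R^k$ to each $x\in X$. The key step is to show that every exposed face of such a body is again such a body. The segments among them behave like the walls of a building: they give reflections of $F$, and these generate a finite linear group. Away from the walls, a Jacobian argument shows that the action cannot compress $F(\infty)$. This yields an open chamber at infinity, and we play ping-pong on the orbit closure of its centre. The reflections are modelled on Leeb's holonomy of transverse spaces \cite{Le}, and the use of incompressible sets and the enveloping semigroup follows Guralnik and Swenson \cite{GS}.

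\medskip

It is natural to ask whether duality can be weakened to $\cL(\Gamma)=X(\infty)$. Ballmann and Buyalo \cite{BB} posed their closing lemma conjecture under this weaker hypothesis; see also \cite[Conjecture 1.1]{GS}. It predicts a positive answer to the next question.

\begin{question}\label{q:closing}
Let $\Gamma$ act properly discontinuously by isometries on a proper CAT(0) space $X$ with $\cL(\Gamma)=X(\infty)$. If the Tits diameter of $X(\infty)$ exceeds $\pi$, must $\Gamma$ contain a rank one isometry?
\end{question}

They proved this when the diameter exceeds $2\pi$. Stadler \cite{St3} proved it for geometric actions on geodesically complete spaces without $3$-flats. We show that the conjecture is false, already in dimension two.

\begin{theorem}\label{thm:counter}
There is a geodesically complete, uniformly locally finite CAT(0) complex $X$ of equilateral triangles, and a free group $\Gamma$ acting on it freely and properly discontinuously, such that:
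\begin{enumerate}
\item $\cL(\Gamma)=X(\infty)$;
\item $X$ contains a rank one line whose endpoints are at Tits distance at least $4\pi/3$;
\item $\Gamma$ contains no rank one isometry.
\end{enumerate}
In particular, $\Gamma$ does not satisfy the duality condition.
\end{theorem}

The complex is a union of apartments in the building of $\PGL_3(\Q_p)$, a \emph{membrane} in the sense of Keel and Tevelev \cite{KT}. The group is infinitely generated, and the example says nothing about cocompact actions.

\subsection*{Plan of the paper}
Section \ref{sec:prelim} collects background. Section \ref{sec:faces} proves the statement about faces, and Section \ref{sec:walls} shows that there are finitely many walls. Theorems \ref{thm:tits} and \ref{thm:minimal} are proved in Section \ref{sec:free}. Section \ref{sec:counter}, which is independent of Sections \ref{sec:faces}--\ref{sec:free}, contains the proof of Theorem \ref{thm:counter}.

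\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is a proper CAT(0) space with base point $o$. Our general references are \cite{Ba,BH}.

\subsection*{Lines, flats and the boundary}
A line $\tau$ \emph{ends} at $\tau(\infty)$. The space $X$ is \emph{geodesically complete} if every segment extends to a line. A \emph{flat} is an isometric embedding $F\colon\R^m\to X$, or its image. For $u\neq0$ we write $F_\infty(u)$ for the endpoint of the ray $t\mapsto F(tu)$. The union $P(F)$ of the flats parallel to $F$ is closed and convex, and splits as $\R^m\times Y$.

The boundary $X(\infty)$ carries the cone topology, which is the topology of locally uniform convergence of the Busemann functions $b_\zeta$, taken modulo constants. The angular metric $\angle$ is lower semicontinuous. We denote by $\varphi^\zeta_t$ the $1$-Lipschitz map that moves each point a distance $t$ towards $\zeta$.

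Along a ray ending at $\xi$, the slope of the convex function $b_\zeta$ increases to $-\cos\angle(\zeta,\xi)$. Hence $b_\zeta$ is affine along a line $\tau$ if and only if
\begin{equation}\label{eq:affine}
\angle(\zeta,\tau(\infty))+\angle(\zeta,\tau(-\infty))\le\pi .
\end{equation}
In that case $\zeta$ is an endpoint of $\tau$, or the rays from $\tau$ to $\zeta$ form a flat half-plane \cite[II.9.3]{BH}. In particular $\zeta\in P(\tau)(\infty)$.

\begin{lemma}\label{lem:halfflat}
If $b_\zeta$ is affine on a flat $F$, with gradient of norm less than $1$, then $P(F)\neq F$.
\end{lemma}

\begin{proof}
By the preceding remark, $\varphi_t^\zeta$ is isometric on every line of $F$. So $\varphi^\zeta_t(F)$ is a flat parallel to $F$. These flats do not all equal $F$, since $\zeta\notin F(\infty)$.
\end{proof}

The next lemma is the $\pi$-convergence of Papasoglu and Swenson \cite{PS}.

\begin{lemma}\label{lem:pi}
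Let $\gamma_j$ be isometries with $\gamma_jo\to\xi$ and $\gamma_j^{-1}o\to\eta$. If $\zeta_j\to\zeta$ and $\gamma_j\zeta_j\to\zeta'$ in $X(\infty)$, then $\angle(\zeta,\eta)+\angle(\zeta',\xi)\le\pi$.
\end{lemma}

\begin{proof}
The function $b_{\zeta_j}$ is convex along $[o,\gamma_j^{-1}o]$. Compare its mean slopes on the initial and terminal subsegments of length $R$, after moving the latter by $\gamma_j$. Letting $j\to\infty$ and then $R\to\infty$ gives $-\cos\angle(\zeta,\eta)\le\cos\angle(\zeta',\xi)$.
\end{proof}

\subsection*{The duality condition}
Points $\xi,\eta\in X(\infty)$ are \emph{dual} if $\gamma_jo\to\xi$ and $\gamma_j^{-1}o\to\eta$ for some $\gamma_j\in\Gamma$. The set of dual pairs is closed and invariant under $\Gamma\times\Gamma$. A line $\sigma$ is \emph{forward recurrent} if $g_j\sigma(t_j+\cdot)\to\sigma$ for some $g_j\in\Gamma$ and $t_j\to\infty$. It is \emph{recurrent} if it is forward recurrent for both orientations.

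\begin{lemma}\label{lem:duality}
Let $X$ be geodesically complete and let $\Gamma$ satisfy the duality condition.
\begin{enumerate}
\item The recurrent lines contain a dense $G_\delta$ subset of the space of lines.
\item The closure of every $\Gamma$-orbit in $X(\infty)$ is minimal.
\item If $\Gamma$ fixes a point of $X(\infty)$, then $X$ splits off a line.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Duality says that every line is nonwandering modulo $\Gamma$ \cite[III.1]{Ba}. Apply Baire's theorem.

(2) Let $\xi_j\in\Gamma\xi$ converge to $\xi'$. Choose lines through $o$ from $\eta_j$ to $\xi_j$, converging to a line from $\eta'$ to $\xi'$. Each $\eta_j$ is dual to $\xi$, and hence so is $\eta'$. As $\angle(\xi',\eta')=\pi$, Lemma \ref{lem:pi} gives $\xi\in\overline{\Gamma\xi'}$.

(3) Let $\zeta$ be fixed. By Lemma \ref{lem:pi} and \eqref{eq:affine}, $b_\zeta$ is affine along every line. Let $\tau$ end at $\zeta$. Along any line starting at $\tau(-\infty)$ the slope of $b_\zeta$ is $-1$, so that line also ends at $\zeta$. Thus $X=P(\tau)$.
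\end{proof}

We use two known theorems.

\begin{theorem}[Ballmann {\cite[III.3]{Ba}}]\label{thm:ballmann}
Let $X$ be a proper CAT(0) space.
\begin{enumerate}
\item Let $\gamma$ be a rank one isometry with attracting and repelling points $\gamma^\pm$. Then $\gamma^n\zeta\to\gamma^+$ for all $\zeta\neq\gamma^-$, and $\gamma^+$ is joined by a line to every other point of $X(\infty)$.
\item If $\Gamma$ satisfies the duality condition and $X$ has a rank one line, then $\Gamma$ contains a rank one isometry. If also $|X(\infty)|>2$, then $\Gamma$ contains a nonabelian free subgroup.
\end{enumerate}
\end{theorem}

\begin{theorem}[Ontaneda--Ricks \cite{OR}]\label{thm:OR}
Let $X$ be proper and geodesically complete, and suppose that its isometry group satisfies the duality condition. Then there is an integer $k\ge1$ such that $P(\tau)$ is isometric to $\R^k$ for a dense $G_\delta$ set of lines $\tau$.
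\end{theorem}

We call $k$ the \emph{rank} of $X$. A line whose parallel set is a $k$-flat is called \emph{regular}.

\subsection*{Convex bodies attached to a flat}
Let $F\colon\R^m\to X$ be a flat. For $x\in X$ and $u\in\R^m$ put
\[
B_F(x,u)=\lim_{t\to\infty}\frac{d(x,F(tu))^2-t^2|u|^2}{2t}.
\]
Thus $B_F(\cdot,u)=|u|\,b_{F_\infty(u)}$, normalized to vanish at $F(0)$. We drop the index $F$ when no confusion can arise.

The function $q\mapsto d(x,F(q))^2-|q|^2$ is convex, so $B(x,\cdot)$ is convex and positively homogeneous. It is therefore the support function of a compact convex set $K(x)\subset\R^m$. For example, $K(F(q))=\{-q\}$.

For $v\neq0$, let $K(x,v)$ be the face of $K(x)$ on which $\ip{\cdot}{v}$ is largest. It is the subdifferential of $B(x,\cdot)$ at $v$. Its support function is the directional derivative
\[
\beta_v(x,w)=\lim_{\varepsilon\to0^+}\varepsilon^{-1}\bigl(B(x,v+\varepsilon w)-B(x,v)\bigr).
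\]

\begin{lemma}\label{lem:bodies}
For all $x,y\in X$ the following hold.
\begin{enumerate}
\item $|B(x,u)-B(x,u')-B(y,u)+B(y,u')|\le d(x,y)\,|u-u'|$. In particular, $K(x)$ and $K(y)$ are at Hausdorff distance at most $d(x,y)$, and so are $K(x,v)$ and $K(y,v)$.
\item $y\in P(F)$ if and only if $K(y)$ is a point.
\item If $y\in P(F|_{\R v})$, then $K(y)=K(y,v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the quadrilateral inequality
\[
|d(x,a)^2-d(x,a')^2-d(y,a)^2+d(y,a')^2|\le 2\,d(x,y)\,d(a,a'),
\]
which holds in every CAT(0) space. Part (3) and one direction of (2) follow from the product structure of parallel sets.

Suppose that $K(y)$ is a point. Let $y_u$ lie at distance $|u|$ from $y$ on the ray to $F_\infty(u)$. The bound on slopes gives $B(y_u,w)\le B(y,w)-\ip uw$ for all $w$, so $K(y_u)=K(y)-u$. By (1), $d(y_u,y_{u'})\ge|u-u'|$. The reverse inequality holds because the angle at infinity between the two rays is the Euclidean angle between $u$ and $u'$. So $u\mapsto y_u$ is a flat parallel to $F$.
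\end{proof}

Call $v$ \emph{smooth} for $F$ if $K(x,v)$ is a point for every $x\in X$. We then write $K(x,v)=\{-\pi_v(x)\}$. The map $\pi_v\colon X\to\R^m$ is $1$-Lipschitz, and $\pi_v\circ F=\mathrm{id}$.

For a convex function on $\R^m$, the set where the subdifferential has dimension at least $d$ has $\sigma$-finite Hausdorff measure $\cH^{m-d}$ \cite{AAC}. Apply this to a convergent positive combination of the functions $B(x_i,\cdot)$, where $(x_i)$ is dense in $X$. Together with Lemma \ref{lem:bodies}(1), this gives the following.

\begin{lemma}\label{lem:singular}
Almost every $v\in\R^m$ is smooth. For $\cH^{m-1}$-almost every $v$, the faces $K(x,v)$, $x\in X$, are points or mutually parallel segments.
\end{lemma}

\section{Calibrations and faces}\label{sec:faces}

In Sections \ref{sec:faces} and \ref{sec:walls}, $X$ is geodesically complete, $\Gamma$ satisfies the duality condition, and the rank $k$ is at least $2$. Let $\cF$ be the set of $k$-flats that are locally uniform limits of parallel sets of regular lines. It is closed and $\Gamma$-invariant. By Theorem \ref{thm:OR}, every line lies in a member of $\cF$. Our aim in this section is Proposition \ref{prop:faces}.

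\begin{definition}
A \emph{calibration} at $\zeta\in X(\infty)$ is a $1$-Lipschitz map $h\colon X\to\R^k$ such that:
\begin{enumerate}
\item $h\circ\varphi_t^\zeta=h+te$ for some unit vector $e$ and all $t\ge0$;
\item every line ending at $\zeta$ lies in a flat of $\cF$ that $h$ maps isometrically onto $\R^k$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:calib}
\begin{enumerate}
\item If $\zeta_j\to\zeta$, then a pointwise limit of calibrations at $\zeta_j$ is a calibration at $\zeta$.
\item If $\sigma$ is regular and forward recurrent, then every line ending at $\sigma(\infty)$ is regular.
\item There is a calibration at every point of $X(\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By geodesic completeness, a line ending at $\zeta$ is a limit of lines ending at $\zeta_j$. The corresponding flats subconverge to a flat of $\cF$.

(2) Let $\xi=\sigma(\infty)$ and $g_j\sigma(t_j+\cdot)\to\sigma$. The maps $g_j\varphi^\xi_{t_j}$ subconverge to a $1$-Lipschitz map $h$. For each $x$, the rays $t\mapsto g_j\varphi^\xi_{t_j+t}(x)$ converge to a line parallel to $\sigma$. So $h$ takes values in $P(\sigma)\cong\R^k$, and it turns $\varphi^\xi_t$ into a translation.

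If $\tau$ ends at $\xi$, then $\varphi_t^\xi$ is an isometry of $P(\tau)$, so $h$ embeds $P(\tau)$ isometrically in $\R^k$. Since $P(\tau)$ contains a $k$-flat, it equals that flat. This proves (2), and shows that $h$ is a calibration at $\xi$.

(3) By Lemma \ref{lem:duality} and Theorem \ref{thm:OR}, such points $\xi$ are dense in $X(\infty)$. Now apply (1).
\end{proof}

Fix $\zeta\in X(\infty)$ and write $\varphi_t=\varphi_t^\zeta$. Let $\widehat X$ be an ultralimit of the pointed spaces $(X,\varphi_j(o))$. It is a complete CAT(0) space. Define
\[
\Phi\colon X\to\widehat X,\qquad \Phi(x)=(\varphi_j(x))_j .
\]
Then $d(\Phi x,\Phi y)=\lim_{t\to\infty}d(\varphi_tx,\varphi_ty)$. If $\tau$ ends at $\zeta$, then $\Phi$ is isometric on $P(\tau)$, and $\Phi(X)$ lies in the parallel set of $\Phi\circ\tau$. This is a version of the transverse space of $\zeta$. A calibration $h$ at $\zeta$ satisfies
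\begin{equation}\label{eq:hlip}
|h(x)-h(y)|\le d(\Phi x,\Phi y).
\end{equation}

\begin{lemma}\label{lem:derivative}
Let $F$ be a flat with $F_\infty(v)=\zeta$, where $|v|=1$, and put $\widehat F=\Phi\circ F$. Then $\beta_v(x,w)=B_{\widehat F}(\Phi x,w)$ for all $x$ and $w$.
\end{lemma}

\begin{proof}
Since $\Phi$ is $1$-Lipschitz, $B_{\widehat F}(\Phi x,u)\le B_F(x,u)$ for all $u$. Equality holds for $u=v$, because $b_\zeta\circ\varphi_t=b_\zeta-t$. As $\Phi x$ lies in the parallel set of $\widehat F(\R v)$,
\[
B_{\widehat F}(\Phi x,v+\varepsilon w)=B_{\widehat F}(\Phi x,v)+\varepsilon B_{\widehat F}(\Phi x,w)\qquad(\varepsilon>0).
\]
Hence $\beta_v(x,w)\ge B_{\widehat F}(\Phi x,w)$.

Along a ray ending at $\zeta$, the slope of $B_F(\cdot,u)$ lies between $-|u|$ and $-\ip uv$. For $u=v+\varepsilon w$ these bounds differ by $O(\varepsilon^2)$. Therefore $\beta_v(\varphi_tx,w)=\beta_v(x,w)-t\ip vw$. With Lemma \ref{lem:bodies}(1), this gives
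\[
|\beta_v(x,w)-\beta_v(y,w)|\le|w|\,d(\Phi x,\Phi y).
\]
Take $y=F(sw)$ and let $s\to\infty$ to obtain $\beta_v(x,w)\le B_{\widehat F}(\Phi x,w)$.
\end{proof}

\begin{lemma}\label{lem:smooth}
If $F\in\cF$ and $v$ is smooth for $F$, then $\pi_v$ is a calibration at $F_\infty(v)$.
\end{lemma}

\begin{proof}
We first find a calibration $h$ at $F_\infty(v)$ with $h\circ F=\mathrm{id}$. Suppose that $F$ is the parallel set of a regular line, so that $P(F)=F$. By parts (2) and (3) of Lemma \ref{lem:bodies}, $P(F|_{\R v})=F$. So every calibration at $F_\infty(v)$ is isometric on $F$, and we can normalize it. In general, $F$ is a limit of such flats $F_j$. Choose $v_j\to v$ smooth for $F_j$ and apply Lemma \ref{lem:calib}(1).

For a unit vector $w$, \eqref{eq:hlip} gives $\ip{h(x)}w\ge s-d(\Phi x,\widehat F(sw))$. Let $s\to\infty$. By Lemma \ref{lem:derivative}, $\ip{-h(x)}w\le\beta_v(x,w)$ for all $w$. So $-h(x)\in K(x,v)$, that is, $h=\pi_v$.
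\end{proof}

The next lemma says that a direction transverse to $\zeta$ in one flat of $\cF$ can be realized along every line ending at $\zeta$.

\begin{lemma}\label{lem:universal}
Let $F\in\cF$, let $v,w$ be orthonormal, and put $\zeta=F_\infty(v)$. Let $\tau$ be a line ending at $\zeta$ and let $x\in\tau$. Then there are a flat $F'\in\cF$ containing $\tau$, and a line $c\subset F'$ orthogonal to $\tau$ with $c(0)=x$, such that $\Phi\circ c$ ends at $\widehat F_\infty(w)$.
\end{lemma}

\begin{proof}
Choose smooth vectors $v_j\to v$ with $(v_j-v)/|v_j-v|\to w$. A subsequence of $\pi_{v_j}$ converges to a calibration $h$ at $\zeta$, with $h\circ F=\mathrm{id}$. Gradients of a convex function taken along such a sequence accumulate only at subgradients that maximize $\ip\cdot w$ \cite[Theorem 24.6]{Ro}. Hence $\ip{h}{w}=-\beta_v(\cdot,w)$.

Let $F'\supset\tau$ be a flat of $\cF$ on which $h$ is isometric, and define $c\subset F'$ by $h(c(s))=h(x)+sw$. By Lemma \ref{lem:derivative}, the Busemann function of $\widehat F_\infty(w)$ decreases at unit speed along $\Phi\circ c$.
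\end{proof}

For $F\in\cF$, put $\cK(F)=\{K_F(x):x\in X\}$.

\begin{proposition}\label{prop:faces}
Let $F\in\cF$. Then $K_F(x,v)\in\cK(F)$ for all $x\in X$ and $v\neq0$.
\end{proposition}

\begin{proof}
Assume $|v|=1$, and let $\Phi$ be associated with $F_\infty(v)$. The set $D=\Phi(P(F|_{\R v}))$ is closed and convex in $\widehat X$. Choose $y\in P(F|_{\R v})$ so that $\Phi y$ is the point of $D$ nearest to $\Phi x$.

Let $w\perp v$ be a unit vector. Lemma \ref{lem:universal} gives a flat $F'\in\cF$ and a line $c\subset F'$ through $x$ such that $\Phi\circ c$ ends at $\widehat F_\infty(w)\in D(\infty)$. Apply the lemma a second time, to the flat $F'$, the direction opposite to $c$, and the line $F|_{\R v}$. This shows that the other endpoint of $\Phi\circ c$ also lies in $D(\infty)$.

The distance from $\Phi\circ c$ to $D$ is thus convex and bounded, hence constant. So $\Phi\circ c$ and its projection to $D$ bound a flat strip, which is crossed orthogonally by $[\Phi x,\Phi y]$ \cite[II.2.12]{BH}. Therefore $B_{\widehat F}(\Phi x,w)=B_{\widehat F}(\Phi y,w)$. The same holds for $w=\pm v$, using the line through $\Phi x$ parallel to $\widehat F(\R v)$. It then holds for all $w$, by the product structure.

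By Lemma \ref{lem:derivative} and Lemma \ref{lem:bodies}(3), $K(x,v)=K(y,v)=K(y)$.
\end{proof}

\section{Finiteness of walls}\label{sec:walls}

Fix a regular recurrent line $\sigma$. Parametrize $F=P(\sigma)$ so that $\sigma(t)=F(te_1)$, and write $\cK=\cK(F)$. Let $\cN$ be the set of unit vectors parallel to a nondegenerate segment belonging to $\cK$. We call the hyperplanes $n^\perp$, $n\in\cN$, the \emph{walls} of $F$, and denote by $s_n$ the linear reflection in $n^\perp$.

\begin{proposition}\label{prop:finite}
There are finitely many walls, and none of them contains $e_1$.
\end{proposition}

The proof takes two lemmas.

\begin{lemma}\label{lem:closed}
The family $\cK$ is closed in the Hausdorff metric, $\cN$ is countable, and no wall contains $e_1$.
\end{lemma}

\begin{proof}
For closedness, it suffices to show that $(y_j)$ is bounded whenever the sets $K(y_j)$ are uniformly bounded. If not, the segments $[F(0),y_j]$ subconverge to a ray on which $B(\cdot,u)\le0$ for every $u$, by convexity. Then $K=\{0\}$ along this ray. By Lemma \ref{lem:bodies}(2) the ray lies in $P(F)=F$. This is impossible, since $K(F(q))=\{-q\}$.

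Let $K(y)$ be a segment parallel to $n$. Then $K(y,v)=K(y)$ for all nonzero $v\in n^\perp$. By Lemma \ref{lem:bodies}(1), if $x$ is close to $y$ then $B(x,\cdot)$ is nondifferentiable at every point of $n^\perp$. A convex function has this property for at most countably many hyperplanes, and $x$ can be taken in a fixed countable set. So $\cN$ is countable.

Finally, Lemma \ref{lem:bodies}(2), applied to $F|_{n^\perp}$, shows that $y\in P(F|_{n^\perp})$. If $e_1\in n^\perp$, this would give $y\in P(\sigma)=F$, and $K(y)$ would be a point.
\end{proof}

\begin{lemma}\label{lem:reflection}
For each $n\in\cN$ there is an affine reflection $r_n$ of $\R^k$, with linear part $s_n$, such that $r_n(I)\in\cK$ for every segment $I\in\cK$ not parallel to $n$.
\end{lemma}

\begin{proof}
Let $K(y)$ be a segment parallel to $n$, and put $H=n^\perp$. Write $P(F|_H)=H\times Y$, so that $F=H\times\ell$ for a line $\ell\subset Y$ with endpoints $\ell^\pm=F_\infty(\pm n)$. We may assume that $\ip{e_1}n>0$.

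\emph{Step 1: $Y$ has a third end.} By Lemma \ref{lem:singular}, we can choose a unit vector $v\in H$ such that every $K(x,v)$ is a point or a segment parallel to $n$. Then $P(F|_{\R v})=H\times Y$, by parts (2) and (3) of Lemma \ref{lem:bodies}. Apply Lemma \ref{lem:universal} with $w=n$ to the line through $y$ parallel to $F|_{\R v}$. We obtain a line through $y$ in $H\times Y$ that ends at $\ell^+$. It is parallel to a line $c\subset Y$, and we put $z=c(-\infty)$. Since $B(y,n)+B(y,-n)>0$, we have $z\neq\ell^-$.

\emph{Step 2: $z$ is joined to $\ell^-$.} Let $z'\in Y(\infty)$. The convex function $b_{z'}\circ F$ depends only on $\ip qn$. Its slope tends to $-\cos\angle(z',\ell^+)$ as $\ip qn\to\infty$.

Let $g_j\sigma(t_j+\cdot)\to\sigma$. The flats $g_jF(t_je_1+\cdot)$ subconverge to a $k$-flat containing $\sigma$, which must be $F$. So a limit of $g_jz'$ has a Busemann function that is affine on $F$, with gradient of norm $|\cos\angle(z',\ell^+)|$. By Lemma \ref{lem:halfflat}, $\angle(z',\ell^+)\in\{0,\pi\}$.

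Thus $\ell^+$ is isolated in the Tits boundary of $Y$. So is $\ell^-$, by backward recurrence. Hence $Y$ contains a line $c'$ from $z$ to $\ell^-$ \cite[II.9.21]{BH}.

\emph{Step 3: transport around the ideal triangle.} Consider the flats $F_+=H\times c$ and $F_-=H\times c'$. They contain lines ending at $\sigma(\infty)$ and at $\sigma(-\infty)$, respectively. By Lemma \ref{lem:calib}(2), both belong to $\cF$.

Parametrize them by $q\mapsto(q_H,c(\ip qn))$ and $q\mapsto(q_H,c'(\ip qn))$, where $q_H$ is the component of $q$ in $H$. Choose the origins of $c$ and $c'$ so that $b_{\ell^+}(c(0))=b_{\ell^+}(\ell(0))$ and $b_z(c'(0))=b_z(c(0))$. Then, for some $a\in\R$ and all $x\in X$,
\begin{align*}
B_{F_+}(x,u)&=B_F(x,u)&&\text{if }\ip un\ge0,\\
B_{F_-}(x,u)&=B_{F_+}(x,u)&&\text{if }\ip un\le0,\\
B_{F_-}(x,u)&=B_F(x,s_nu)+a\ip un&&\text{if }\ip un\ge0.
\end{align*}

Let $I\in\cK$ be a segment not parallel to $n$, and choose $u\perp I$ with $\ip un>0$. Then $I$ is its own face in each of the directions $\pm u$. We now apply Proposition \ref{prop:faces} three times.
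\begin{itemize}
\item If $I=K_F(x)$, then $I=K_F(x,u)=K_{F_+}(x,u)$. So $I\in\cK(F_+)$.
\item If $I=K_{F_+}(x')$, then $I=K_{F_-}(x',-u)$. So $I\in\cK(F_-)$.
\item If $I=K_{F_-}(x'')$, then $I=s_nK_F(x'',s_nu)+an$. So $s_nI+an\in\cK$.
\end{itemize}
We can therefore take $r_n(q)=s_nq+an$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
Let $W$ be the group generated by the $r_n$, and let $L$ be its linear part. By Lemma \ref{lem:reflection}, $L$ preserves $\cN$. It suffices to prove that every $L$-orbit in $\cN$ is finite. Indeed, $L$ acts faithfully on the span of $\cN$, so it is then finite and contains finitely many reflections.

We claim that the angle between any $n,n'\in\cN$ is a rational multiple of $\pi$. Otherwise, start with a segment in $\cK$ parallel to $n$, and apply $r_{n'},r_n,r_{n'},\dots$ in turn. Lemma \ref{lem:reflection} applies at each step. The resulting segments stay bounded, because $r_n$ and $r_{n'}$ have a common fixed point, and their directions are dense in a circle. This contradicts Lemma \ref{lem:closed}.

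Next, any finitely many reflections $s_{n_1},\dots,s_{n_l}$ generate a finite group. The inner products between vectors in the orbits of the $n_i$ are cosines of rational multiples of $\pi$. They lie in the field generated by the coordinates of the $n_i$, and a finitely generated field contains only finitely many such cosines. So these orbits are finite.

Let $T$ be the span of the translation vectors in $W$; it is $L$-invariant. By the last paragraph, each finitely generated subgroup of $W$ acts on $\R^k/T$ through a finite group, and so has a fixed point there. Fixed sets are affine subspaces, so $W$ itself has a fixed point in $\R^k/T$. In other words, $W$ preserves an affine subspace $T'$ parallel to $T$.

Now let $I\in\cK$ be a segment parallel to $n$. Apply a word in the generators $r_m$ to $I$, but skip any letter $r_m$ for which the current segment is parallel to $m$. Skipping does not affect the direction. Thus, for every $n'\in Ln$, the family $\cK$ contains a segment parallel to $n'$ that has the same length as $I$ and whose midpoint is at the same distance from $T'$.

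Choose translations in $W$ whose vectors form a basis of $T$, and write them and their inverses as words in the $r_m$. For all but finitely many directions $n'$, no letter of these words has to be skipped. For such $n'$, we can use these translations to move our segment into a fixed bounded set.

Since $\cK$ is closed, $\cN$ contains all accumulation points of $Ln$. If $Ln$ were infinite, its closure would be an orbit of positive dimension of the compact group $\overline L$. This contradicts the countability of $\cN$.
\end{proof}

\section{Chambers and free subgroups}\label{sec:free}

We keep the hypotheses and notation of Section \ref{sec:walls} until the proofs of the main theorems. Put $\xi=\sigma(\infty)$ and $\eta=\sigma(-\infty)$, and identify $F(\infty)$ with the unit sphere of $\R^k$.

Let $\cE$ be the \emph{enveloping semigroup}, that is, the closure of $\Gamma$ in the space of all self-maps of $X(\infty)$ with the topology of pointwise convergence. By lower semicontinuity, its elements are $1$-Lipschitz for $\angle$. We use the following standard fact \cite{Au}. If $J\subset\cE$ is a minimal left ideal and $\psi\in J$, then there is an idempotent $\theta\in J$ such that $\theta J$ is a group with identity $\theta$ that contains $\psi$.

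\begin{lemma}\label{lem:open}
Suppose that $\psi\in\cE$ fixes $\xi$ and maps $X(\infty)$ into $F(\infty)$. Then $\psi(F(\infty))$ is a neighbourhood of $\xi$ in $F(\infty)$.
\end{lemma}

\begin{proof}
Every calibration at $\xi$ is isometric on $F$. By Lemma \ref{lem:calib}(1), there is a neighbourhood $U$ of $\xi$ in $X(\infty)$ such that every calibration $h$ at a point of $U$ satisfies
\begin{equation}\label{eq:det}
\bigl|\det\bigl(h(F(e_i))-h(F(0))\bigr)_{1\le i\le k}\bigr|\ge\tfrac12 .
\end{equation}

Choose $g_j\in\Gamma$ converging to $\psi$ on a countable dense subset of the sphere $F(\infty)$ that contains $\xi$. Define $\Psi_j\colon\R^k\to\R^k$ by
\[
\ip{\Psi_j(u)}{e_i}=B(g_j^{-1}F(0),u)-B(g_j^{-1}F(e_i),u).
\]
By Lemma \ref{lem:bodies}(1), these maps are uniformly Lipschitz. They converge locally uniformly to $\Psi(u)=|u|\,\psi(u/|u|)$.

By the same lemma, for unit vectors $u$ the difference between the Busemann functions of $g_jF_\infty(u)$ and $g_j\xi$ is $|u-e_1|$-Lipschitz. So there is a ball $\Omega$ about $e_1$ such that $g_jF_\infty(u)\in U$ for all $u\in\Omega$ and all large $j$. By Proposition \ref{prop:finite}, we may assume that $\Omega$ meets no wall.

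If a face $K(x,u)$ is a nondegenerate segment, then it belongs to $\cK$ by Proposition \ref{prop:faces}, and so $u$ lies in a wall. Hence, by Lemma \ref{lem:singular}, the set $\Sigma$ of nonsmooth points of $\Omega$ satisfies $\cH^{k-1}(\Sigma)=0$. In particular $\Omega\setminus\Sigma$ is connected: any two of its points are joined to almost every third point by segments that avoid $\Sigma$.

On $\Omega\setminus\Sigma$ the derivative of $\Psi_j$ exists and is continuous, because the coordinates of $\Psi_j$ are differences of convex functions differentiable there. Its rows are $\pi_u(g_j^{-1}F(e_i))-\pi_u(g_j^{-1}F(0))$. By Lemma \ref{lem:smooth}, $\pi_u\circ g_j^{-1}$ is a calibration at a point of $U$. So \eqref{eq:det} shows that $\det D\Psi_j$ has constant sign and absolute value at least $1/2$ on $\Omega\setminus\Sigma$.

Pass to a subsequence on which this sign is constant. Jacobians are weakly continuous, so $\det D\Psi$ has that sign and absolute value at least $1/2$ almost everywhere in $\Omega$. Up to a reflection, $\Psi$ is thus a nonconstant map of bounded distortion. By Reshetnyak's theorem \cite{Re}, it is open.
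\end{proof}

\begin{proposition}\label{prop:contract}
Suppose that $X\neq F$. Then there is a minimal closed invariant set $M\subsetneq X(\infty)$ with the following properties.
\begin{enumerate}
\item Every constant map $M\to M$ is the restriction of an element of $\cE$.
\item There are points $c^\pm\in M$, nonempty open sets $V^\pm\subset M$, and a sequence $\gamma_j\in\Gamma$ such that $\gamma_j^{\pm1}\to c^\pm$ uniformly on compact subsets of $V^\pm$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the chamber.} Let $g_j\sigma(t_j+\cdot)\to\sigma$, and let $f\in\cE$ be a cluster point of $(g_j)$. For every $\zeta$, the function $b_{f\zeta}$ is affine along $\sigma$, with slope $-\cos\angle(\zeta,\xi)$. So
\begin{equation}\label{eq:fold}
f\zeta\in F(\infty)\qquad\text{and}\qquad\angle(f\zeta,\xi)=\angle(\zeta,\xi).
\end{equation}

Let $J$ be a minimal left ideal of $\cE$. The set $J\xi$ is closed and invariant, so it contains $\xi$ by Lemma \ref{lem:duality}(2). Composing with $f$, we find $\psi\in J$ as in Lemma \ref{lem:open}. Let $\theta$ be the identity of the group containing $\psi$, and put
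\[
\Delta=\theta(X(\infty))=\psi(X(\infty))\subset F(\infty).
\]
This is the fixed set of the $1$-Lipschitz map $\theta$. So it is closed, and it contains every geodesic of length less than $\pi$ between two of its points. By Lemma \ref{lem:open}, $\xi$ is an interior point of $\Delta$.

For each $\chi\in\cE$, the map $\theta\chi\theta$ is invertible in $\theta J$, so it restricts to an isometry of $\Delta$. In particular, every $\chi\in\cE$ is isometric on $\Delta$.

\emph{Step 2: $\Delta\neq F(\infty)$.} Suppose that $\Delta=F(\infty)$. Let $\zeta\in X(\infty)$ and put $a=\theta\zeta$. Then $\angle(\zeta,-a)\ge\angle(a,-a)=\pi$. The point $\zeta$ is dual to some $\zeta'$, so Lemma \ref{lem:pi} provides $\chi\in\cE$ with $\angle(\chi b,\zeta')\le\pi-\angle(b,\zeta)$ for all $b\in X(\infty)$. Hence $\chi(-a)=\zeta'$, and
\[
\pi=\angle(\chi a,\chi(-a))\le\pi-\angle(a,\zeta).
\]
So $\zeta=a$, and $X(\infty)=F(\infty)$. Every line ending at $\xi$ is then parallel to $\sigma$. This gives $X=F$, contrary to our assumption.

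\emph{Step 3: the set $M$.} The cone over $\Delta$ is a proper convex cone with nonempty interior. So the normalized centroid $c^+$ of $\Delta$ is defined, lies in the interior of $\Delta$, and is fixed by all isometries of $\Delta$. Let $M=\cE c^+$ be its orbit closure, which is minimal. Then $\theta(M)=\{c^+\}$, and composing $\theta$ with elements of $\cE$ gives (1). Moreover $M\cap\Delta=\{c^+\}$, so $M\neq X(\infty)$.

Put $\alpha=\angle(c^+,\xi)<\pi$. Applying $\theta$ shows that $\angle(m,\xi)\ge\alpha$ for all $m\in M$. We claim that, for some $\varepsilon>0$,
\begin{equation}\label{eq:isolated}
m\in M,\ \ \angle(m,\xi)\le\alpha+\varepsilon\quad\Longrightarrow\quad m=c^+ .
\end{equation}

We first check this for $m\in F(\infty)$. Let $m_j\in M\cap F(\infty)$ converge in the sphere to a point $m$ with $\angle(m,\xi)=\alpha$. The arc from $\xi$ to $m$ begins inside $\Delta$, where $\theta$ is the identity. Its image under $\theta$ is a path from $\xi$ to $c^+$ of length at most $\alpha$, hence the arc $[\xi,c^+]$. The two arcs have the same length and share an initial piece, so $m=c^+$. Thus $m_j\in\Delta$ for large $j$, and so $m_j=c^+$. By compactness, a suitable $\varepsilon$ exists.

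Now let $m\in M$ be arbitrary with $\angle(m,\xi)\le\alpha+\varepsilon$. By \eqref{eq:fold} and the case just treated, $fm=c^+$ and $\angle(m,\xi)=\alpha$. Choose $\gamma_j\in\Gamma$ with $\gamma_jo\to\xi$ and $\gamma_j^{-1}o\to\eta$, and let $\chi$ be a cluster point. By Lemma \ref{lem:pi},
\[
\alpha\le\angle(\chi m,\xi)\le\pi-\angle(m,\eta).
\]
By \eqref{eq:affine}, $m\in F(\infty)$. This proves \eqref{eq:isolated}.

\emph{Step 4: contraction.} The set $V^+=\{m\in M:\angle(m,\eta)>\pi-\alpha-\varepsilon\}$ is open in $M$ and contains $c^+$. By Lemma \ref{lem:pi} and \eqref{eq:isolated}, $\gamma_j\to c^+$ uniformly on compact subsets of $V^+$.

Repeat the construction with $\sigma$ reversed, to obtain $\theta^-$, $\Delta^-$ and $c^-$. The maps $\theta^-$ and $\theta$ embed each of the compact sets $\Delta$ and $\Delta^-$ isometrically in the other, so these embeddings are onto. Hence $c^-=\theta^-c^+\in M$. The reversed construction therefore gives the same set $M$, and it provides $V^-$.
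\end{proof}

We can now prove the first two theorems.

\begin{proof}[Proof of Theorem \ref{thm:tits}]
The two cases are mutually exclusive. If $X$ is Euclidean, then $\Gamma$ is linear and Tits' theorem applies.

Otherwise, write $X=\R^m\times X'$, where $X'$ is not a point and has no Euclidean factor \cite[II.6.15]{BH}. The group $\Gamma$ acts on $X'$, and this action satisfies the duality condition. A free subgroup of the image lifts to $\Gamma$. So we may assume that $X=X'$. Then $|X(\infty)|>2$, and if the rank is $1$ we are done by Theorem \ref{thm:ballmann}(2).

Suppose that the rank is at least $2$, and take $M$ from Proposition \ref{prop:contract}. By Lemma \ref{lem:duality}(3), $M$ is not a point. By property (1) it is then infinite. Being minimal, it has no isolated points.

We need the following observation. \emph{Given finite sets $A_1,A_2\subset M$ and nonempty open sets $U_1,U_2\subset M$, there is $g\in\Gamma$ with $gA_1\subset U_1$ and $g^{-1}A_2\subset U_2$.} Take a net $(g_i)$ in $\Gamma$ that converges on $M$ to a constant in $U_1$, and such that $g_i^{-1}$ converges to some $\chi\in\cE$. Choose $h\in\Gamma$ with $h^{-1}\chi(A_2)\subset U_2$. Then $g=g_ih$ works for large $i$.

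Put
\[
(x_1,x_2,x_3,x_4)=(c^+,c^-,c^+,c^-),\qquad (V_1,V_2,V_3,V_4)=(V^-,V^+,V^-,V^+),
\]
and fix $y_0\in M$. Using the observation, choose $k_1,\dots,k_4\in\Gamma$ in turn so that
\[
k_j^{-1}\bigl(\{y_0\}\cup\{k_ix_i:i<j\}\bigr)\subset V_j\qquad\text{and}\qquad k_jx_j\in\bigcap_{i<j}k_iV_i .
\]
The intersection on the right is nonempty because it contains $y_0$. Then $k_ix_i\in k_jV_j$ whenever $i\neq j$.

Pick $y\in\bigcap_jk_jV_j$ different from the four points $k_ix_i$. Choose compact neighbourhoods $N_i$ of $k_ix_i$ in $M$ that miss $y$ and satisfy $N_i\subset k_jV_j$ for $j\neq i$. Put $C_j=\{y\}\cup\bigcup_{i\neq j}N_i$. For large $l$, the elements $a=k_1\gamma_lk_2^{-1}$ and $b=k_3\gamma_lk_4^{-1}$ satisfy
\[
aC_2\subset N_1,\qquad a^{-1}C_1\subset N_2,\qquad bC_4\subset N_3,\qquad b^{-1}C_3\subset N_4 .
\]
So every nontrivial reduced word in $a$ and $b$ sends $y$ into some $N_i$. Hence $\langle a,b\rangle$ is free of rank $2$.
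\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minimal}]
Let $\Gamma$ be such a group. Its limit set is nonempty, closed and invariant, so it equals $X(\infty)$. The points dual to a given point then also form a nonempty closed invariant set. So any two points of $X(\infty)$ are dual, and the duality condition holds. If the rank were at least $2$, Proposition \ref{prop:contract} would contradict minimality. So the rank is $1$, and Theorem \ref{thm:ballmann}(2) applies.
\end{proof}

\section{Failure of the closing lemma}\label{sec:counter}

Fix a prime $p$. Let $\cB$ be the Euclidean building of $\PGL_3(\Q_p)$, whose vertices are the homothety classes $[\Lambda]$ of lattices in $\Q_p^3$. The projective plane $\PP=\PP^2(\Q_p)$ is a closed subset of $\cB(\infty)$. The ray from $[\Lambda]$ to $[x]\in\PP$, where $x\in\Lambda$ is primitive, passes through the vertices $[\Lambda+p^{-j}\Z_px]$.

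Three independent points $m_1,m_2,m_3\in\PP$ determine an apartment $A(m_1,m_2,m_3)$. It contains $[\Lambda]$ if and only if the reductions of the $m_i$ in $\PP(\Lambda/p\Lambda)$ are independent.

\subsection*{Membranes}
Let $M\subset\PP$ be a closed set that is not contained in a line. Let $X_M\subset\cB$ be the union of the apartments determined by triples in $M$, equipped with its length metric. For finite $M$, these complexes were studied in \cite{KT}.

Write $M_\Lambda$ for the reduction of $M$ in $\PP(\Lambda/p\Lambda)$. The link of a vertex $[\Lambda]$ of $X_M$ is the union of the hexagons given by the independent triples in $M_\Lambda$. That is, it is the incidence graph of the points of $M_\Lambda$ and the lines through at least two of them. Its edges have length $\pi/3$.

\begin{lemma}\label{lem:membrane}
The complex $X_M$ is CAT(0) and geodesically complete. No element of $\PGL_3(\Q_p)$ that preserves $M$ acts on $X_M$ as a rank one isometry.
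\end{lemma}

\begin{proof}
The links of $X_M$ are subgraphs of the links of $\cB$, so $X_M$ is locally CAT(0). It has no free faces, since it is a union of apartments. For the first assertion it remains to show that $X_M$ is connected and simply connected \cite[II.4.1, II.5.10]{BH}.

Fix $m\in M$. A triangle of $X_M$ at a vertex $[\Lambda]$ lies in an apartment $A(m_1,m_2,m_3)$, and we may order the points so that it corresponds to the flag $(\bar m_1,\bar m_1\bar m_2)$. Replace $m_1$ by $m$ if $\bar m=\bar m_1$, replace $m_2$ by $m$ if $\bar m$ is another point of that line, and replace $m_3$ by $m$ otherwise. The new apartment still contains the triangle. So the flow $\varphi_t=\varphi^m_t$ of $\cB$ preserves $X_M$.

Let $\rho\colon\cB\to T$ be the projection to the tree of $\Q_p^3/m$. The image $\rho(X_M)$ is the union of the lines of $T$ that join images of points of $M\setminus\{m\}$, so it is a subtree. Let $\R\times T\subset\cB$ be the parallel set of a line ending at $m$. The flow carries every compact subset of $\cB$ into $\R\times T$ in finite time.

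Let $C\subset X_M$ be compact, and let $T_0\subset\rho(X_M)$ be a finite subtree containing $\rho(C)$. Each edge of $T_0$ is the image of a segment in $X_M$. Flowing these segments shows that $[t_0,\infty)\times T_0\subset X_M$ for some $t_0$. This contractible set contains $\varphi_t(C)$ for large $t$. So every compact subset of $X_M$ can be contracted in $X_M$.

The flow is $1$-Lipschitz for the length metric, so all rays from $X_M$ to $m$ are asymptotic in $X_M$. Thus $M$ embeds equivariantly in $X_M(\infty)$ as a closed set. If a rank one isometry $\gamma$ preserved $M$, then $\gamma^+\in M$ by Theorem \ref{thm:ballmann}(1). But every point of $M$ lies in the boundary of a flat plane, whereas $\gamma^+$ makes angle $\pi$ with every other point.
\end{proof}

\subsection*{Construction of the group}
Give $\PP$ the standard ultrametric $d([x],[y])=\|x\wedge y\|/(\|x\|\,\|y\|)$. Projective maps are Lipschitz, and $\PGL_3(\Z_p)$ acts by isometries. Let $\cO$ be the set of points congruent to $[1:1:0]$ modulo $p$. It is open, and at distance $1$ from its complement.

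\begin{definition}
Let $G$ be a finitely generated free group with a homomorphism to $\PGL_3(\Q_p)$, and let $S\subset\PP$ be finite and nonempty. The pair $(G,S)$ is \emph{admissible} if:
\begin{enumerate}
\item[(A1)] each $s\in S$ lies in a disc $D_s$ with $\sum_{\gamma\in G}\Lip(\gamma|_{D_s})<\infty$;
\item[(A2)] $GS\cap\cO=\emptyset$ and $\cH^1(\overline{GS})=0$;
\item[(A3)] no nontrivial element of $G$ acts isometrically on $\PP$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:extend}
Let $(G,S)$ be admissible, and let $x_1,x_2,x_3$ be a basis of $\Q_p^3$ with $[x_i]\in GS$. Arbitrarily close to it there is a basis $a,b,c$ which, for some nonzero $\delta\in\Z_p$, has the following property. Suppose that $|\lambda|$ and $|\mu|^{-1}$ are large enough. Let $g=\mathrm{diag}(\lambda,1,\mu)$ in the basis $a,b,c$, and let $q=\delta a+b+\delta\mu c$. Then $(G*\langle g\rangle,\,S\cup\{[q]\})$ is admissible.
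\end{lemma}

\begin{proof}
Put $Z=\overline{GS}$. Shrink the discs $D_s$ so that every $\gamma D_s$ has diameter less than $1$, and hence misses $\cO$. Each $[x_i]$ lies in one of the sets $\gamma D_s$; call it $U_i$. The Lipschitz constants of the elements of $G$ on $U_i$ are summable. In particular, the $G$-orbits of points of $U_i$ accumulate only in $Z$.

\emph{Choice of the basis.} Almost every line of $\PP$ misses $Z$, since $\cH^1(Z)=0$. For $\gamma\neq1$ and $x\in\{a,b,c\}$, it is a proper algebraic condition on $(a,b,c)$ that $\gamma[x]$ should lie on one of the lines $ab$ and $bc$. So we can choose $a,b,c$ near $x_1,x_2,x_3$ such that these two lines miss the compact set
\[
Z\cup(G\setminus\{1\})\{[a],[b],[c]\}.
\]

Choose discs $D_a\subset U_1$, $D_b\subset U_2$ and $D_c\subset U_3$ about $[a]$, $[b]$ and $[c]$, and put $N=D_a\cup D_b\cup D_c$. The Lipschitz constants are bounded, so after shrinking these discs and the $D_s$, the set
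\[
E=\bigcup_{s\in S}GD_s\ \cup\ (G\setminus\{1\})N
\]
has positive distance from both lines. Note that $E\cup N$ misses $\cO$. Let $C_0$ be the sum, over $\gamma\in G$, of the largest Lipschitz constant of $\gamma$ on one of these finitely many discs.

\emph{Dynamics of $g$.} Let $\varepsilon>0$. If $|\lambda|$ and $|\mu|^{-1}$ are large, then $g^nE\subset D_a$ and $g^{-n}E\subset D_c$ for all $n\ge1$, and $\Lip(g^n|_E)\le\varepsilon^{|n|}$ for all $n\neq0$. This is clear in the affine charts centred at $[a]$ and $[c]$, where $g$ is linear. Choose $\varepsilon$ so that
\[
\kappa=\frac{2C_0\varepsilon}{1-\varepsilon}<1\qquad\text{and}\qquad C_0^2\varepsilon<1 .
\]

Work in homogeneous coordinates for the basis $a,b,c$. Choose $\delta$ so small that a point lies in $D_a$, $D_b$ or $D_c$ whenever the corresponding coordinate exceeds the other two by a factor of at least $|\delta|^{-1}$. Assume also that $|\lambda|,|\mu|^{-1}\ge|\delta|^{-2}$. Then
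\[
g^n[q]=[\delta\lambda^n:1:\delta\mu^{n+1}]
\]
lies in $D_a$ for $n\ge1$, in $D_b$ for $n\in\{0,-1\}$, and in $D_c$ for $n\le-2$. The same holds on a small disc $D_q$ about $[q]$. This disc has positive distance from both lines, so $\sum_n\Lip(g^n|_{D_q})<\infty$.

\emph{Admissibility.} Put $G'=G*\langle g\rangle$ and $S'=S\cup\{[q]\}$. Write $w\in G'$ as
\[
w=\gamma_rg^{n_r}\cdots\gamma_1g^{n_1}\gamma_0,\qquad n_i\neq0,\quad \gamma_i\neq1\ \text{ for }0<i<r,
\]
and apply it to $D_s$ or $D_q$ one syllable at a time. Each power of $g$ is applied to a subset of $E$, or to $D_q$ itself, and maps it into one of the discs of $N$. Each nontrivial $\gamma_i$ then maps that disc back into $E$. So $G'S'\subset E\cup N$ misses $\cO$.

The sum of the Lipschitz constants over all $w$ is bounded by a geometric series with ratio $\kappa$, which gives (A1). If $r\ge1$, then $\Lip(w|_{D_s})\le C_0(C_0\varepsilon)^r<1$, which gives (A3).

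Finally, let $y=\lim w_js_j$ with $w_j\in G'$ and $s_j\in S'$. Read the words $w_j$ from the left, passing to subsequences so that each syllable is either constant or tends to infinity. There are four possibilities.
\begin{itemize}
\item The first syllable that tends to infinity lies in $G$. Then $y\in G'Z$.
\item It is a power of $g$. Then $y\in G'\{[a],[c]\}$.
\item The words are constant. Then $y\in G'S'$.
\item The words have constant prefixes of every length. Then, for each $r$, the point $y$ lies in the closure of a set $\gamma_rg^{n_r}\cdots\gamma_1g^{n_1}(E)$.
\end{itemize}
For fixed $r$, the diameters of the sets in the last case add up to at most $\kappa^r$. Hence $\cH^1(\overline{G'S'})=0$, and (A2) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Start with the trivial group $G_0$ and the set
\[
S_0=\{[1:0:0],\,[0:1:0],\,[0:0:1],\,[1:1:1]\}.
\]
We construct increasing admissible pairs $(G_j,S_j)$ by performing one task at each step.

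A \emph{task} consists of a basis $x_1,x_2,x_3$ with $[x_i]\in G_jS_j$, and of positive integers $s,t,R$. Each $x_i$ is a power of $p$ times a fixed representative of $[x_i]$. Let $\Lambda$ be the lattice spanned by the $x_i$. To perform the task, apply Lemma \ref{lem:extend} with $a,b,c$ congruent to $x_1,x_2,x_3$ modulo $p^R\Lambda$, and with $\lambda=p^{-ls}$ and $\mu=p^{lt}$ for some large $l\ge R$. Only countably many tasks arise, so we can arrange that each one is eventually performed.

Put
\[
\Gamma=\bigcup_jG_j,\qquad M=\overline{\bigcup_jG_jS_j},\qquad X=X_M .
\]
By (A3), the free group $\Gamma$ embeds in $\PGL_3(\Q_p)$ and meets the open subgroup $\PGL_3(\Z_p)$ trivially. So it is discrete, and it acts freely and properly discontinuously on $X$. Lemma \ref{lem:membrane} shows that $X$ is CAT(0) and geodesically complete, and it gives (3).

To prove (2), consider the vertex $[\Z_p^3]$. Its link contains the line through $[1:0:0]$ and $[0:1:0]$, and the line through $[0:0:1]$ and $[1:1:1]$. Modulo $p$, these lines meet only at $[1:1:0]$. That point is not in the reduction of $M$, because $M\cap\cO=\emptyset$. So the two lines are at distance at least $4\pi/3$ in the link.

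The corresponding two edges form a geodesic, which we extend to a line. A flat half-plane bounded by it would give a path of length $\pi$ between them in the link, so the line has rank one. The map from the Tits boundary to the link does not increase lengths, so its endpoints are at Tits distance at least $4\pi/3$.

To prove (1), consider a task and the resulting $g$ and $q$. The points $[a]$ and $[c]$ are the limits of $g^{\pm n}[q]$, so the apartment $A([a],[q],[c])$ lies in $X$. The lattice $\Lambda$ is spanned by $a,q,c$, and $g\Lambda$ is spanned by $\lambda a,q,\mu c$. So this apartment contains both $[\Lambda]$ and $g[\Lambda]$. The geodesic of $\cB$ joining them is therefore a geodesic of $X$.

This geodesic also lies in $A([a],[b],[c])$. That apartment agrees with $A=A([x_1],[x_2],[x_3])$ on a ball about $[\Lambda]$ whose radius tends to infinity with $R$. As $R\to\infty$, the points $g[\Lambda]$ thus converge in $X\cup X(\infty)$ to the endpoint of the ray in $A$ through the lattices spanned by $p^{-ls}x_1,\,x_2,\,p^{lt}x_3$. Varying $s$, $t$ and the order of the basis gives a dense subset of $A(\infty)$. So $A(\infty)\subset\cL(\Gamma)$ for every apartment $A$ determined by three points of $\bigcup_jG_jS_j$.

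Every triangle of $X$ lies in such an apartment, because $\bigcup_jG_jS_j$ is dense in $M$. Given a ray in $X$, follow it for a long time, and then continue straight inside such an apartment containing the last piece. The result is again a ray, and it ends in $\cL(\Gamma)$. So $\cL(\Gamma)$ is dense in $X(\infty)$. As it is closed, (1) follows.

Finally, by (2), (3) and Theorem \ref{thm:ballmann}(2), $\Gamma$ does not satisfy the duality condition.
\end{proof}

\begin{thebibliography}{HIJKW}

\bibitem[AAC]{AAC} G. Alberti, L. Ambrosio and P. Cannarsa, \emph{On the singularities of convex functions}, Manuscripta Math. \textbf{76} (1992).

\bibitem[Au]{Au} J. Auslander, \emph{Minimal flows and their extensions}, North-Holland, 1988.

\bibitem[Ba]{Ba} W. Ballmann, \emph{Lectures on spaces of nonpositive curvature}, DMV Seminar 25, Birkh\"auser, 1995.

\bibitem[BB]{BB} W. Ballmann and S. Buyalo, \emph{Periodic rank one geodesics in Hadamard spaces}, Contemp. Math. \textbf{469} (2008).

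\bibitem[BE]{BE} W. Ballmann and P. Eberlein, \emph{Fundamental groups of manifolds of nonpositive curvature}, J. Differential Geom. \textbf{25} (1987).

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CS]{CS} P.-E. Caprace and M. Sageev, \emph{Rank rigidity for CAT(0) cube complexes}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem[CE]{CE} S.-S. Chen and P. Eberlein, \emph{Isometry groups of simply connected manifolds of nonpositive curvature}, Illinois J. Math. \textbf{24} (1980).

\bibitem[EH]{EH} P. Eberlein and J. Heber, \emph{A differential geometric characterization of symmetric spaces of higher rank}, Publ. Math. IH\'ES \textbf{71} (1990).

\bibitem[Fa]{Fa} D. Farley, \emph{Finiteness and CAT(0) properties of diagram groups}, Topology \textbf{42} (2003).

\bibitem[GS]{GS} D. Guralnik and E. Swenson, \emph{A `transversal' for minimal invariant sets in the boundary of a CAT(0) group}, arXiv:1102.3138.

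\bibitem[HIJKW]{HIJKW} J. Hou, H. Izeki, R. Ji, A. Karlsson and Y. Wu, \emph{Torsion subgroups and fixed-point rigidity in CAT(0) geometry}, arXiv:2603.26158.

\bibitem[JW]{JW} R. Ji and Y. Wu, \emph{The Tits alternative for visibility spaces}, arXiv preprint, October 2025.

\bibitem[KT]{KT} S. Keel and J. Tevelev, \emph{Geometry of Chow quotients of Grassmannians}, Duke Math. J. \textbf{134} (2006).

\bibitem[Le]{Le} B. Leeb, \emph{A characterization of irreducible symmetric spaces and Euclidean buildings of higher rank by their asymptotic geometry}, Bonner Math. Schriften \textbf{326} (2000).

\bibitem[OR]{OR} P. Ontaneda and R. Ricks, \emph{Intrinsic rank in CAT(0) spaces}.

\bibitem[OP]{OP} D. Osajda and P. Przytycki, \emph{Tits alternative for $2$-dimensional CAT(0) complexes}, Forum Math. Pi \textbf{10} (2022).

\bibitem[PS]{PS} P. Papasoglu and E. Swenson, \emph{Boundaries and JSJ decompositions of CAT(0)-groups}, Geom. Funct. Anal. \textbf{19} (2009).

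\bibitem[Re]{Re} Yu. G. Reshetnyak, \emph{Space mappings with bounded distortion}, Amer. Math. Soc., 1989.

\bibitem[Ri]{Ri} R. Ricks, \emph{A rank rigidity result for CAT(0) spaces with one-dimensional Tits boundaries}, arXiv:1806.00147.

\bibitem[Ro]{Ro} R. T. Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.

\bibitem[St1]{St1} S. Stadler, \emph{CAT(0) spaces of higher rank I}, arXiv:2212.07082.

\bibitem[St2]{St2} S. Stadler, \emph{CAT(0) spaces of higher rank II}, arXiv:2212.07092.

\bibitem[St3]{St3} S. Stadler, \emph{Rank rigidity for CAT(0) spaces without 3-flats}, arXiv:2212.07100.

\bibitem[Ti]{Ti} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra \textbf{20} (1972).

\end{thebibliography}

\end{document}
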